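\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\betti}{\beta_{(2)}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CX}{CX_{(2)}}
\newcommand{\En}{\mathcal E}

\begin{document}

\title[The first $\ell^2$-Betti number and boundaries]{The first $\ell^2$-Betti number, convergence actions, and the Singer conjecture for negatively curved $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first $\ell^2$-Betti number of a closed negatively curved manifold of dimension at least three vanishes. This settles the Singer conjecture for negatively curved $4$-manifolds. We also prove that every finitely presented group with positive first $\ell^2$-Betti number is a non-elementary convergence group, and hence acylindrically hyperbolic. Both proofs represent a class in coarse $\ell^2$-cohomology by a function with connected superlevel and sublevel sets.
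\end{abstract}

\maketitle

\section{Introduction}

The Singer conjecture predicts that the $\ell^2$-Betti numbers of a closed aspherical manifold vanish outside the middle dimension (see~\cite[Chapter~11]{luck}). It originated as a question about $L^2$-harmonic forms in negative curvature~\cite{dodziuk}, and even in that setting it has been open from dimension four on. In dimension four, Poincar\'e duality reduces it to the vanishing of the first $\ell^2$-Betti number.

Sauer and Schr\"odl~\cite{SS}, building on work of Pansu~\cite{pansu}, showed that the vanishing of an $\ell^2$-Betti number is detected by a complex of square-integrable coarse cochains which does not refer to the group action. We use this description to choose a cocycle for its geometric properties. Comparing it with its translates leads to the following result.

\begin{thm}\label{thm: main}
Let $G$ be a word-hyperbolic group with $H^1(G,\Z G)=0$ and $H^2(G,\Z G)=0$. Then $\betti^1(G)=0$.
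\end{thm}

\begin{cor}\label{cor: singer}
Let $M$ be a closed aspherical manifold of dimension $n\ge 3$ with word-hyperbolic fundamental group, for example a closed manifold of negative sectional curvature. Then the $\ell^2$-Betti numbers of $M$ vanish in degrees $1$ and $n-1$. In particular, if $n=4$, then $M$ satisfies the Singer conjecture, and $\chi(M)\ge|\operatorname{sign}(M)|$ if $M$ is oriented.
\end{cor}

The same cocycle can be used to construct a boundary for groups that are not assumed to be hyperbolic. We write \textbf{lcsc} for locally compact and second countable, and we use Petersen's $\ell^2$-Betti numbers of unimodular lcsc groups~\cite{petersen}.

\begin{thm}\label{thm: convergence}
A compactly presented unimodular lcsc group $G$ with $\betti^1(G)>0$ admits a non-elementary convergence action. In particular, every finitely presented group with positive first $\ell^2$-Betti number is acylindrically hyperbolic.
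\end{thm}

The last statement answers a question raised by Osin~\cite{osin}. By~\cite{DGO}, such a group is SQ-universal and contains a non-abelian free subgroup. So the first $\ell^2$-Betti number of a finitely presented simple group is zero.

We do not prove the Singer conjecture for aspherical $4$-manifolds whose fundamental group is not hyperbolic, and our method says nothing about degrees $2,\dots,n-2$.

\subsubsection*{Previous results}
The Singer conjecture is known for locally symmetric spaces~\cite{borel}, for K\"ahler hyperbolic manifolds~\cite{gromov}, and, by~\cite{lott+luck} and geometrization, in dimension three. Vanishing theorems under pinching assumptions on the curvature are due to Donnelly--Xavier~\cite{DX} and Jost--Xin~\cite{JX}. Davis--Okun~\cite{DO} and Okun--Schreve~\cite{OS} treated $4$-manifolds coming from reflection groups and hierarchies.

Osin~\cite{osin} proved acylindrical hyperbolicity for finitely presented groups with positive first $\ell^2$-Betti number that virtually surject onto~$\Z$. A related problem was recently posed in~\cite[Problem~5.1]{OTY}.

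Several of our ingredients come from earlier work. The function we use is the potential of the free unit current~\cite[Chapter~9]{LP}. The connectivity of minimal cuts in finitely presented groups is due to Babson--Benjamini~\cite{BB}, with a short proof by Tim\'ar~\cite{timar}. Continuous $\ell^p$-classes on boundaries of hyperbolic groups, and the equivalence relations they define, were studied by Bourdon--Pajot~\cite{BP} and Bourdon--Kleiner~\cite{BK}. The route from a dendrite to a splitting of the group is taken from the work of Bowditch~\cite{bowditch-tree}, Levitt~\cite{levitt} and Swarup~\cite{swarup} on cut points.

\subsubsection*{Structure of the paper}
In Section~\ref{sec: dipoles} we recall coarse $\ell^2$-cohomology in degree one and introduce dipoles. In Section~\ref{sec: convergence} we show that the level sets of distant dipoles rarely meet and deduce Theorem~\ref{thm: convergence}. In Section~\ref{sec: hyperbolic}, which is independent of Section~\ref{sec: convergence}, we extend dipoles to the boundary of a hyperbolic group and prove Theorem~\ref{thm: main}.

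\section{Coarse $\ell^2$-cohomology and dipoles}\label{sec: dipoles}

Let $G$ be a compactly generated lcsc group with left Haar measure $\mu$. Let $S$ be a compact symmetric generating neighbourhood of the identity $e$, let $d$ be its word metric, and write $B(x,R)=xS^R$ and $|x|=d(e,x)$. We write $g\to\infty$ if $g$ leaves every compact set. All functions are real-valued.

The Fr\'echet space $\CX^1(G)$ consists of the measurable functions $\alpha$ on $G^2$, up to null sets, for which all the semi-norms
\[
\|\alpha\|_R=\Bigl(\int_{d(x,y)\le R}\alpha(x,y)^2\,d\mu(x)\,d\mu(y)\Bigr)^{1/2}
\]
are finite. The action of $G$ by left translations is continuous and preserves these semi-norms. For a measurable function $f$ on $G$ put $\delta f(x,y)=f(y)-f(x)$. Let
\[
D(G)=\{f\mid \delta f\in\CX^1(G)\},\qquad
D_0(G)=\{f\mid \delta f\in\overline{\delta L^2(G)}\}.
\]
By Fubini's theorem, functions in $D(G)$ are locally square-integrable and every coarse $1$-cocycle has the form $\delta f$. Hence the first reduced coarse $\ell^2$-cohomology of $G$ is the Fr\'echet space $D(G)/D_0(G)$. In degree one the results of~\cite[Sections~2 and~3]{SS} read as follows.

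\begin{thm}\label{thm: SS}
If $G$ is unimodular, then $\betti^1(G)>0$ if and only if $D(G)\ne D_0(G)$.
\end{thm}

\begin{lem}\label{lem: trivial classes}
A function $f\in D(G)$ lies in $D_0(G)$ in each of the following cases.
\begin{enumerate}
\item $f$ is bounded and has a limit at infinity.
\item There is a sequence $g_n\to\infty$ with $g_nf-f\in D_0(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that the limit is $0$. Let $f_\epsilon=\max(-\epsilon,\min(\epsilon,f))$. Then $f-f_\epsilon\in L^2(G)$, and $\delta f_\epsilon\to0$ in $\CX^1(G)$ as $\epsilon\to0$ by dominated convergence.

(2) A continuous functional on $\CX^1(G)$ is given by integration against an $L^2$-function on some set $\{d(x,y)\le R\}$. The action of $G$ on this set is proper and measure preserving, so $g_n\delta f\to0$ weakly. The claim follows since $\overline{\delta L^2(G)}$ is weakly closed.
\end{proof}

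\begin{defn}
A \emph{model graph} for $G$ is a connected graph $\Gamma$ of bounded degree with vertex set $V\subset G$, together with a Borel retraction $\pi\colon G\to V$, such that the inclusion of $V$ is a quasi-isometry, $\pi$ has bounded distance from the identity, and $\inf_v\mu(\pi^{-1}(v))>0$.
\end{defn}

If $G$ is discrete, the Cayley graph is a model graph. In general, let $V$ be a maximal set of points with mutual distances at least $3$, choose $\pi$ with $vS\subset\pi^{-1}(v)\subset vS^2$, and join vertices whose distance is at most a fixed number $r_0\ge5$.

For $F\colon V\to\R$ and an edge $\sigma$, let $|\nabla F(\sigma)|$ be the absolute difference of the values of $F$ at the ends of $\sigma$. Put $\En(F)=\sum_\sigma|\nabla F(\sigma)|^2$. The functions with $\En(F)<\infty$, modulo constants, form a Hilbert space $\mathcal D(\Gamma)$ with norm $\En^{1/2}$. The next lemma is the averaging argument of~\cite{pansu,SS} in degree one.

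\begin{lem}\label{lem: transfer}
Let $F\in\mathcal D(\Gamma)$ and $f=F\circ\pi$. For every $R$ there is a Borel function $w_R\in L^2(G)$ which tends to $0$ at infinity and satisfies
\begin{equation}\label{eq: majorant}
|f(y)-f(y')|\le w_R(x)\qquad\text{for all }y,y'\in B(x,R).
\end{equation}
The map $F\mapsto F\circ\pi$ induces a continuous surjection $\mathcal D(\Gamma)\to D(G)/D_0(G)$.
\end{lem}

\begin{proof}
Let $w_R(x)$ be the sum of $|\nabla F|$ over the edges in the ball of radius $R'$ around $\pi(x)$ in $\Gamma$. If $R'$ is large in terms of $R$, then~\eqref{eq: majorant} holds. As the degree is bounded, $w_R$ tends to $0$ at infinity and $\|w_R\|_2^2\le C_R\En(F)$. Continuity follows from $\|\delta f\|_R^2\le\mu(S^R)\|w_R\|_2^2$.

Given $f'\in D(G)$, let $F'(v)$ be the mean of $f'$ over $\pi^{-1}(v)$. By Jensen's inequality, both $\En(F')$ and $\|f'-F'\circ\pi\|_2^2$ are at most a constant times $\|\delta f'\|_R^2$ for some $R$. This proves surjectivity.
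\end{proof}

\begin{defn}
Let $a,b\in V$ be adjacent. The \emph{dipole} with poles $a,b$ is the function $U$ with $\En(U)<\infty$ and $U(b)=0$ such that $\langle U,F\rangle=F(a)-F(b)$ for all $F\in\mathcal D(\Gamma)$.
\end{defn}

It exists by the Riesz representation theorem, and $U(a)=\En(U)\ge U(a)^2$. We call a set of vertices connected if it spans a connected subgraph.

\begin{lem}\label{lem: dipoles}
\leavevmode
\begin{enumerate}
\item Let $U$ be the dipole with poles $a,b$, and let $s\in\R$. If $\{U>s\}$ is non-empty, then it is connected and contains $a$. If $\{U<s\}$ is non-empty, then it is connected and contains $b$. In particular, $0\le U\le U(a)\le1$.
\item If $D(G)\ne D_0(G)$, then $U\circ\pi\notin D_0(G)$ for some dipole $U$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $Q$ is a component of $\{U>s\}$ with $a\notin Q$. Let $F$ be equal to $U-s$ on $Q$ and to $0$ elsewhere. Along every edge the increment of $F$ lies between $0$ and the increment of $U$. Hence
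\[
\En(F)\le\langle U,F\rangle=F(a)-F(b)\le0 .
\]
So $F$ is constant, contradicting $F(a)=0$ and $F|_Q>0$. For the sets $\{U<s\}$, apply this to $U(a)-U$, the dipole with poles $b,a$.

(2) A function orthogonal to all dipoles is constant, so the dipoles span a dense subspace of $\mathcal D(\Gamma)$. Now use Lemma~\ref{lem: transfer}.
\end{proof}

\section{Convergence actions}\label{sec: convergence}

A continuous action of $G$ on a compact metrizable space $Y$ is a \emph{convergence action} if every sequence in $G$ tending to infinity has a subsequence $(g_n)$ for which there are $z^+,z^-\in Y$ such that $g_n\to z^+$ uniformly on compact subsets of $Y\setminus\{z^-\}$. The points $z^+$ that arise in this way form the \emph{limit set}. The action is \emph{non-elementary} if the limit set is infinite; see~\cite{tukia} for the basic theory.

In this section $G$ is compactly presented. Then $G$ is coarsely simply connected~\cite[Chapters~6 and~8]{CH}. Taking $r_0$ large, we obtain a model graph $\Gamma$ for which $H_1(\Gamma;\F_2)$ is generated by closed paths of length at most some number $L$. This is our only use of compact presentability.

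\begin{lem}[\cite{BB,timar}]\label{lem: cuts}
Suppose that $A\subset V$ and $V\setminus A$ are connected, and let $\Pi$ be the set of edges between them. Then any two edges of $\Pi$ are joined by a sequence of edges of $\Pi$ in which consecutive terms have distance at most $L$ in $\Gamma$.
\end{lem}

\begin{proof}
Otherwise there is a partition $\Pi=\Pi_1\sqcup\Pi_2$ into non-empty sets such that no closed path of length at most $L$ uses edges from both. Every closed path crosses $\Pi$ an even number of times. So the short closed paths, and hence all closed paths, cross $\Pi_1$ an even number of times. But there is a closed path which enters $A$ through $\Pi_1$, leaves it through $\Pi_2$, and crosses $\Pi$ nowhere else.
\end{proof}

Let $U$ be a dipole and $u=U\circ\pi$. After a left translation of the model graph we may assume that the pole $a$ is $e$. The following estimate has the shape of Behrstock's inequality for subsurface projections~\cite{behrstock}.

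\begin{prop}\label{prop: inequality}
There is a function $\epsilon\colon G\to[0,\infty)$ tending to $0$ at infinity such that for all $g,x\in G$
\[
|u(x)-u(g)|\cdot|u(g^{-1}x)-u(g^{-1})|\le\epsilon(g).
\]
\end{prop}

\begin{proof}
Let $s\in(0,U(e))$ not be a value of $U$. Let $A_s=\{u>s\}\subset G$, and let $W_s$ be the set of endpoints of edges between $\{U>s\}$ and $\{U<s\}$. We say that a set \emph{divides} two points if it contains exactly one of them. By Lemmas~\ref{lem: dipoles} and~\ref{lem: cuts} there are positive integers $r$ and $R$, independent of $s$, with the following properties.
\begin{enumerate}
\item[(i)] $e\in W_s$, and any two points of $W_s$ are joined by a sequence in $W_s$ with steps of length at most $r$.
\item[(ii)] For $v\in W_s$, the ball $B(v,r)$ meets $A_s$ and its complement.
\item[(iii)] If $d(y,y')\le r$ and $A_s$ divides $y$ and $y'$, then $d(y,W_s)\le R$.
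\end{enumerate}

Fix $g$ and $x$. Let $J$ be the open interval between $u(x)$ and $u(g)$, and let $J'$ be the open interval between $u(g^{-1}x)$ and $u(g^{-1})$. Let $s\in J$ and $t\in J'$ not be values of $U$. Then $A_s$ divides $x$ and $g$, and $gA_t$ divides $x$ and $e$. We claim that
\begin{equation}\label{eq: walls meet}
d(W_s,gW_t)\le 2R .
\end{equation}
Suppose not. Walk from $x$ to $e$ in steps of length $1$, and stop at the first point $y$ within distance $R$ of $W_s\cup gW_t$. By~(iii), neither $A_s$ nor $gA_t$ divides $x$ and $y$. If $d(y,W_s)\le R$, then by~(i) we can continue from $y$ to $e$ in steps of length at most $r$ inside the $R$-neighbourhood of $W_s$. All these points have distance greater than $R$ from $gW_t$. So $gA_t$ does not divide $x$ and $e$, a contradiction. If $d(y,gW_t)\le R$, we continue in the same way to $g\in gW_t$ and find that $A_s$ does not divide $x$ and $g$. This proves~\eqref{eq: walls meet}.

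Let $w=w_{2R+r+1}$ be as in Lemma~\ref{lem: transfer}. By~\eqref{eq: walls meet}, (ii) and~\eqref{eq: majorant}, there is a ball of radius $1$ all of whose points $y$ satisfy
\[
|s-u(y)|\le w(y)\qquad\text{and}\qquad|t-u(g^{-1}y)|\le w(g^{-1}y).
\]
So for almost every $(s,t)\in J\times J'$ the set of such $y$ has measure at least $\mu(S)$. Integrating over $(s,t)$ gives
\[
\mu(S)\,|J|\,|J'|\le4\int_Gw(y)\,w(g^{-1}y)\,d\mu(y).
\]
The right-hand side is a matrix coefficient of the regular representation, so it tends to $0$ as $g\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: convergence}]
By Theorem~\ref{thm: SS} and Lemma~\ref{lem: dipoles} we can choose $u$ as above with $u\notin D_0(G)$. For $\psi\in C_c(G)$ put
\[
u_\psi(x)=\int_G\psi(h)\,u(hx)\,d\mu(h).
\]
Then $u_\psi\in D(G)$ and $\|u_\psi\|_\infty\le\|\psi\|_1$. The set of these functions is separable in the supremum norm and invariant under left translations, which act norm-continuously on it. Let $\overline G$ be the spectrum of the closed unital algebra generated by $C_0(G)$ and the functions $u_\psi$. It is a metrizable compactification of $G$ to which the left action extends continuously. The functions $u_\psi$ separate the points of the compact space $Y=\overline G\setminus G$.

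Let $\psi,\psi'\in C_c(G)$ be supported in $B(e,R)$, and let $h,h'\in B(e,R)$. We apply Proposition~\ref{prop: inequality} to $hx$ and $k=hgh'^{-1}$. Since $d(k,hg)\le R$, $d(k^{-1},h'g^{-1})\le R$ and $0\le u\le1$, we obtain
\[
|u(hx)-u(hg)|\cdot|u(h'g^{-1}x)-u(h'g^{-1})|\le\epsilon(k)+w_R(k)+w_R(k^{-1}).
\]
As $g\to\infty$, the right-hand side tends to $0$ uniformly in $h$ and $h'$. Integrating against $|\psi(h)\psi'(h')|$ and using the density of $G$ in $\overline G$, we get
\begin{equation}\label{eq: smoothed}
\lim_{g\to\infty}\ \sup_{x\in\overline G}\ |u_\psi(x)-u_\psi(g)|\cdot|u_{\psi'}(g^{-1}x)-u_{\psi'}(g^{-1})|=0 .
\end{equation}

Every sequence tending to infinity has a subsequence with $g_n\to z^+$ and $g_n^{-1}\to z^-$ in $\overline G$, where $z^\pm\in Y$. Let $x_n\in Y$ converge to $x\ne z^-$. Choose $\psi$ with $u_\psi(x)\ne u_\psi(z^-)$. Then~\eqref{eq: smoothed}, applied to $g=g_n^{-1}$, shows that $u_{\psi'}(g_nx_n)\to u_{\psi'}(z^+)$ for every $\psi'$. Hence $g_nx_n\to z^+$. So the action on $Y$ is a convergence action. Its limit set is $Y$, because $G$ is dense in $\overline G$.

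Suppose that $Y$ is finite. Since $D(G)\ne D_0(G)$, the group $G$ is not compact, and neither is the kernel of its action on $Y$. For $g$ in this kernel, $gu_\psi-u_\psi$ vanishes on $Y$. So $u_\psi\in D_0(G)$ by the two parts of Lemma~\ref{lem: trivial classes}. If $\psi$ runs through an approximate identity, then $\delta u_\psi\to\delta u$ in $\CX^1(G)$. Thus $u\in D_0(G)$, a contradiction.

Finally, discrete groups with a non-elementary convergence action are acylindrically hyperbolic by a theorem of Sun~\cite{sun}.
\end{proof}

\section{Boundaries of hyperbolic groups}\label{sec: hyperbolic}

Let $G$ be an infinite word-hyperbolic group, and use its Cayley graph as the model graph. Translates of dipoles are again dipoles. The Gromov product $(x|y)=\frac12(|x|+|y|-d(x,y))$ satisfies
\[
(x|z)\ge\min\{(x|y),(y|z)\}-\kappa
\]
for some $\kappa\ge0$. Fix $\lambda\in(0,1)$ with $\lambda^{-\kappa}\le2$. By Frink's lemma~\cite[Section~2.2]{BS} there is a metric $\varrho$ on $G$ with
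\begin{equation}\label{eq: visual}
\tfrac14\lambda^{(x|y)}\le\varrho(x,y)\le\lambda^{(x|y)}\qquad\text{for }x\ne y.
\end{equation}

The following lemma is an analogue of the classical oscillation estimate for monotone functions in the plane.

\begin{lem}\label{lem: oscillation}
Let $u$ be a dipole. There are a number $t_0$ and a function $\eta\colon G\to[0,\infty)$ with
\[
\lim_{t\to\infty}\sum_{|p|=t}\eta(p)^2=0
\]
such that $|u(x)-u(p)|\le\eta(p)$ whenever $|p|\ge t_0$ and $p$ lies on a geodesic from $e$ to $x$.
\end{lem}

\begin{proof}
Let $a,b$ be the poles. Define $c$ by $\lambda^{-c}=8$, and put $t_0=c+\max\{|a|,|b|\}$. Let $E(p)$ be the set of edges both of whose ends $y$ satisfy $(p|y)\ge|p|-c$. We will prove the estimate with
\[
\eta(p)^2=C\sum_{\sigma\in E(p)}|\nabla u(\sigma)|^2
\]
for a constant $C$. If $|p|=|p'|=t$ and $E(p)\cap E(p')\ne\emptyset$, then $d(p,p')\le2c+2\kappa$. So for fixed $t$ the sets $E(p)$ have uniformly bounded overlap. The ends of their edges have distance at least $t-c$ from $e$. As $\En(u)<\infty$, it follows that $\sum_{|p|=t}\eta(p)^2\to0$.

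Let $p$ and $x$ be as in the statement, let $t=|p|$, and let $s<u(x)$. By Lemma~\ref{lem: dipoles} there is a path $x=x_0,x_1,\dots,x_n=a$ on which $u>s$. By~\eqref{eq: visual} we have $\varrho(x,p)\le\lambda^t\le\varrho(x,a)$. For $\tau\in(0,\lambda^t]$ let $i$ be minimal with $\varrho(x,x_{i+1})\ge\tau$, and put $z_\tau=x_i$. Then
\begin{equation}\label{eq: exit}
\varrho(x,z_\tau)<\tau\le\varrho(x,z_\tau)+\lambda^{|z_\tau|-1}.
\end{equation}
Hence $\varrho(p,z_\tau)\le2\lambda^t$ and $(p|z_\tau)\ge t-c$. Equivalently,
\[
|z_\tau|\ge t+d(p,z_\tau)-2c .
\]
Choose a geodesic $\gamma_\tau$ from $p$ to $z_\tau$, depending only on the vertex $z_\tau$. Let $y$ be a vertex on $\gamma_\tau$ and $j=d(p,y)$. The triangle inequality gives $|y|\ge t+j-2c$. Therefore
\[
(p|y)\ge t-c\qquad\text{and}\qquad(y|z_\tau)\ge t+j-2c .
\]
The first inequality shows that the edges of $\gamma_\tau$ lie in $E(p)$. The second, together with~\eqref{eq: visual} and~\eqref{eq: exit}, gives
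\begin{equation}\label{eq: spread}
|\tau-\varrho(x,y)|\le C_1\lambda^{t+j},\qquad C_1=(1+\lambda^{-1})\lambda^{-2c}.
\end{equation}

Choose $\tau$ uniformly at random in $(0,\lambda^t]$, and let $\theta(\sigma)$ be the probability that $\gamma_\tau$ uses the edge $\sigma$. If $\sigma$ has distance $j$ from $p$, then $\theta(\sigma)\le2C_1\lambda^j$ by~\eqref{eq: spread}. Each $\gamma_\tau$ uses at most one edge at distance $j$ from $p$. Hence
\[
\sum_\sigma\theta(\sigma)^2\le\sum_{j\ge0}2C_1\lambda^j=:C .
\]
For every $\tau$ we have $s-u(p)\le u(z_\tau)-u(p)\le\sum_{\sigma\in\gamma_\tau}|\nabla u(\sigma)|$. Averaging over $\tau$ and applying the Cauchy--Schwarz inequality, we get $s-u(p)\le\eta(p)$. Now let $s$ tend to $u(x)$. The bound $u(p)-u(x)\le\eta(p)$ follows in the same way from a path in a sublevel set from $x$ to $b$.
\end{proof}

\begin{prop}\label{prop: area}
Every dipole extends continuously to $G\cup\partial G$. If $u$ and $v$ are dipoles, then the image of $(u,v)\colon\partial G\to\R^2$ has Lebesgue measure zero.
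\end{prop}

\begin{proof}
Let $(x|y)\ge t\ge t_0$, where $t$ is an integer. Let $p$ and $p'$ be the points at distance $t$ from $e$ on geodesics from $e$ to $x$ and $y$. Then $d(p,p')\le4\kappa$ and
\[
|u(x)-u(y)|\le\eta(p)+\eta(p')+|u(p)-u(p')| .
\]
The right-hand side tends to $0$ uniformly as $t\to\infty$. This yields the continuous extension.

Let $\eta_u$ and $\eta_v$ be the functions from Lemma~\ref{lem: oscillation} for $u$ and $v$, and let $t$ be large. Every $\xi\in\partial G$ is the end of a geodesic ray from $e$. If $p$ is the point of this ray with $|p|=t$, then $(u(\xi),v(\xi))$ lies in the rectangle with centre $(u(p),v(p))$ and side lengths $2\eta_u(p)$ and $2\eta_v(p)$. The total area of these rectangles is at most
\[
2\sum_{|p|=t}\bigl(\eta_u(p)^2+\eta_v(p)^2\bigr),
\]
which tends to $0$.
\end{proof}

From now on we assume that $H^1(G,\Z G)=H^2(G,\Z G)=0$. By Bestvina--Mess~\cite{BM}, $H^{k+1}(G,\Z G)$ is the $k$-th reduced \v Cech cohomology of $\partial G$. So $\partial G$ is connected and $\check H^1(\partial G;\Z)=0$. A connected boundary of a hyperbolic group is locally connected and has no cut point~\cite{BM,bowditch-tree,swarup}. (For a negatively curved manifold, $\partial G$ is a sphere of dimension at least two, and these facts are clear.)

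A closed set \emph{separates} two points if they lie in different components of its complement. We include a proof of the following classical Phragm\'en--Brouwer property.

\begin{lem}\label{lem: PB}
If a closed set $K\subset\partial G$ separates two points, then some closed connected subset of $K$ separates them.
\end{lem}

\begin{proof}
The space $\partial G$ is locally path-connected. So a closed set avoiding the two points separates them if and only if it meets every path between them. By compactness and Zorn's lemma we may assume that $K$ is minimal with this property.

Suppose that $K=K_1\sqcup K_2$ with $K_1,K_2$ closed and non-empty. Neither of them separates the two points. The open sets $\partial G\setminus K_i$ cover $\partial G$. By the Mayer--Vietoris sequence and $\check H^1(\partial G;\Z)=0$, every locally constant integer-valued function on $\partial G\setminus K$ is a difference of locally constant functions on $\partial G\setminus K_1$ and $\partial G\setminus K_2$. It therefore takes the same value at the two points, a contradiction.
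\end{proof}

A \emph{dendrite} is a locally connected metrizable continuum that contains no circle. A metrizable continuum is a dendrite if and only if any two distinct points are separated by a third point~\cite[Theorem~10.2]{nadler}.

\begin{prop}\label{prop: dendrite}
If $\betti^1(G)>0$, then there is a continuous $G$-equivariant surjection $q\colon\partial G\to Y$ onto a dendrite with more than one point.
\end{prop}

\begin{proof}
By Theorem~\ref{thm: SS} and Lemma~\ref{lem: dipoles} there is a dipole $u\notin D_0(G)$. Its extension to $\partial G$ is not constant, by Lemma~\ref{lem: trivial classes}. Put $u_g(\xi)=u(g\xi)$ and
\[
\Phi=(u_g)_{g\in G}\colon\partial G\to\R^G .
\]
Let $q\colon\partial G\to Y$ be the quotient map that collapses each component of each fibre of $\Phi$ to a point. By the monotone-light factorization theorem~\cite[Chapter~XIII]{nadler}, $Y$ is a metrizable continuum. It has more than one point. Since $G$ permutes the fibres of $\Phi$, it acts on $Y$ by homeomorphisms and $q$ is equivariant.

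Call $s\in\R$ \emph{good} if $u_h(u_g^{-1}(s))$ is a null set for all $g,h\in G$, where the preimage is taken in $\partial G$. By Proposition~\ref{prop: area} and Fubini's theorem, almost every $s$ is good.

Let $\xi,\xi'\in\partial G$ with $q(\xi)\ne q(\xi')$. Choose finite sets $G_1\subset G_2\subset\cdots$ exhausting $G$. For each $g$ choose nested closed intervals $I_{g,k}$ that shrink to $u_g(\xi)$ as $k\to\infty$, and whose endpoints are good and different from $u_g(\xi)$ and $u_g(\xi')$. Let $N_k$ be the component of $\xi$ in $\bigcap_{g\in G_k}u_g^{-1}(I_{g,k})$. The intersection of the decreasing continua $N_k$ is a connected subset of a fibre of $\Phi$. So $\xi'\notin N_k$ for some $k$. It follows that
\[
K=\bigcup_{g\in G_k}u_g^{-1}(\partial I_{g,k})
\]
separates $\xi$ and $\xi'$. By Lemma~\ref{lem: PB}, so does a continuum $K_0\subset K$.

For every $h$ the set $u_h(K_0)$ is connected and null, hence a point. Thus $q(K_0)$ is a single point $z$. By the choice of the endpoints, $z$ differs from $q(\xi)$ and $q(\xi')$. The components of $\partial G\setminus q^{-1}(z)$ are open, and they are unions of fibres of $q$, because these fibres are connected. So their images partition $Y\setminus\{z\}$ into open sets, and $q(\xi)$ and $q(\xi')$ lie in different ones. Hence $Y$ is a dendrite.
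\end{proof}

Let $Y$ be as in Proposition~\ref{prop: dendrite}, and write $[y,y']$ for the unique arc between two of its points. A geodesic metric compatible with the topology~\cite{bing} makes $Y$ an $\R$-tree. The set $T$ of cut points of $Y$ contains the interior of every arc. So $T$ is a non-empty subtree, on which $G$ acts by homeomorphisms. Arcs are always assumed to have more than one point.

\begin{lem}\label{lem: arcs}
No element of infinite order in $G$ maps an arc of $T$ into itself.
\end{lem}

\begin{proof}
Suppose that $gI\subset I$ for such an element $g$ and an arc $I\subset T$. Replacing $g$ by $g^2$, we may assume that $g$ preserves the orientation of $I$. Let $z^+,z^-\in Y$ be the images of the attracting and the repelling fixed point of $g$ in $\partial G$; they may coincide. As $k\to\infty$ we have $g^ky\to z^+$ for $y\ne z^-$, and $g^{-k}y\to z^-$ for $y\ne z^+$. In particular, $z^+\in I$.

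Let $y_0\ne z^+$ be an endpoint of $I$, and let $O$ be the component of $Y\setminus\{z^+\}$ containing $y_0$. Since $g$ maps $[z^+,y_0]$ into itself, the open set $O$ is $g$-invariant. Moreover, all the points $g^{-k}y_0$ with $k\ge0$ lie in the closed subset $\{y\mid y_0\in[z^+,y]\}$ of $Y$, which is contained in $O$. Thus $z^-\in O$.

As $z^+\in T$ is a cut point, there is a point $y\notin O\cup\{z^+\}$. The points $g^{-k}y$ stay outside the open set $O$ but converge to $z^-\in O$. This is impossible.
\end{proof}

We need one consequence of the theory of group actions on $\R$-trees.

\begin{thm}[Levitt, Rips, Bestvina--Feighn]\label{thm: rips}
Let a non-elementary word-hyperbolic group act by homeomorphisms on an $\R$-tree without a global fixed point. Suppose that no element maps an arc onto a proper subset of itself, and that pointwise stabilizers of arcs are finite. Then the group splits non-trivially over a finite or two-ended subgroup.
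\end{thm}

Indeed, since the group is finitely presented, \cite[Theorem~1]{levitt} provides an isometric action on an $\R$-tree without a global fixed point, such that every subgroup fixing an arc of the new tree fixes an arc of the old one. Finite subgroups of a hyperbolic group have bounded order, so the new action is stable. Its minimal subtree is not a line, because the group is non-elementary. Now~\cite[Theorem~9.5]{BF} gives a splitting over a finite-by-cyclic subgroup.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
We may assume that $G$ is infinite. Then $G$ is one-ended. Suppose that $\betti^1(G)>0$, and let $q\colon\partial G\to Y$ and $T\subset Y$ be as above. The action on $\partial G$ is minimal and $Y$ has more than one point, so $G$ has no fixed point in $Y$. An element of finite order cannot map an arc onto a proper subset of itself. By Lemma~\ref{lem: arcs}, no other element does so either, and stabilizers of arcs of $T$ are torsion groups. Torsion subgroups of hyperbolic groups are finite. Therefore Theorem~\ref{thm: rips} applies to $T$.

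Being one-ended, $G$ does not split over a finite subgroup. So it splits over a two-ended subgroup, and the two limit points of this subgroup disconnect $\partial G$~\cite{bowditch-cut}. By Lemma~\ref{lem: PB}, one of them is a cut point of $\partial G$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: singer}]
Let $G=\pi_1(M)$. By Poincar\'e duality, $H^k(G,\Z G)=H^k_c(\widetilde M;\Z)$ vanishes for $k\ne n$. Hence $\betti^1(G)=0$ by Theorem~\ref{thm: main}, and $\betti^0(G)=0$ since $G$ is infinite. Poincar\'e duality for $\ell^2$-Betti numbers gives the vanishing in degrees $n-1$ and $n$. If $n=4$, then $\chi(M)=\betti^2(G)$, and this number is at least $|\operatorname{sign}(M)|$ by Atiyah's $L^2$-signature theorem (see~\cite{luck}).
\end{proof}

\begin{rem}
Neither of the two main theorems survives the removal of its finiteness assumption. Anderson~\cite{anderson} constructed simply connected manifolds of pinched negative curvature and dimension at least three that carry non-zero $L^2$-harmonic $1$-forms. So a compact quotient is needed in Corollary~\ref{cor: singer}. Lemma~\ref{lem: oscillation} holds on any hyperbolic graph of bounded degree; the decisive use of the group is Theorem~\ref{thm: rips}.

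There are also finitely generated torsion groups with positive first $\ell^2$-Betti number~\cite{osin-torsion}, and these are not acylindrically hyperbolic. Section~\ref{sec: dipoles} applies to them without change, so what fails for them is the connectivity of cuts in Lemma~\ref{lem: cuts}. The proof of Theorem~\ref{thm: convergence} does apply to discrete groups of type $FP_2$, since the Cayley graph of such a group satisfies the hypothesis on $H_1(\Gamma;\F_2)$.
\end{rem}

\end{document}
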